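\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bLS}{\mathbf{LS}}
\newcommand{\NC}{\mathbf{NC}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
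\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[When can the universal estimates be improved?]{Oscillatory integral operators and variable Schr\"odinger propagators: when can the universal estimates be improved?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 3$ odd, we determine exactly which real analytic H\"ormander-type operators on $\R^n$ satisfy $L^p$ bounds beyond the universal range for their signature. The only obstruction is a family of characteristic curves which lies in a submanifold of dimension $\frac{n+1}{2}$ and whose frequencies form cylinders. We also characterise the phases for which the variable Schr\"odinger propagator, the Kakeya maximal function and the Nikodym maximal function beat their universal estimates. No translation invariance, constant rank or algebraicity is assumed. The main ingredient is an inverse theorem for the bush argument, which places near-extremal configurations on a fixed finite-dimensional family of analytic submanifolds.
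\end{abstract}

\maketitle
\tableofcontents

\section{Background}

\subsection{Oscillatory integral operators and variable Schr\"odinger propagators}
Throughout, $n=2m+1\geq 3$ is odd and $z=(x,t)\in\R^{2m}\times\R$. Let $\D_\rho$ be the set of $(x,t;y)\in\R^n\times\R^{2m}$ with $|x|,|t|,|y|<\rho$. A real function $\phi(z;y)$, defined near the origin, is a \textit{H\"ormander-type phase} if
\begin{itemize}
\item[H1)] $\det\partial^2_{xy}\phi\neq0$;
\item[H2)] each hypersurface $\Sigma_z$, parametrised by $y\mapsto\partial_z\phi(z;y)$, has non-degenerate second fundamental form.
\end{itemize}
If this form has $n_+$ positive and $n_-$ negative eigenvalues, we call $\sigma:=|n_+-n_-|$ the \textit{signature} and put $d(\phi):=\min\{n_+,n_-\}=m-\sigma/2$. We normalise $\partial_y\phi(0;0)=0$. For an amplitude $a\in C_c^\infty(\D_\rho)$ and $\lambda\geq1$, the H\"ormander-type operator and the variable Schr\"odinger propagator are
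\[
S^\lambda f(z):=\int e^{i\lambda\phi(z/\lambda;y)}a(z/\lambda;y)f(y)\,\ud y,\qquad U^\lambda f:=S^\lambda\hat f .
\]
We use the notation of \cite{CGGHIW} for estimates. Each statement below asserts that, for some $\rho>0$, the inequality holds for all such $a$, all $\varepsilon>0$ and all $\lambda\geq1$.
\begin{enumerate}[I)]
\item $\bH_{p\to q}(\phi)$: \ $\|S^\lambda f\|_{L^q(\R^n)}\lesssim_{a}\|f\|_p$.
\item $\bLS_q(\phi;\alpha)$: \ $\|U^\lambda f\|_{L^q(\R^n)}\lesssim_{a,\varepsilon}\lambda^{\alpha+\varepsilon}\|f\|_q$.
\end{enumerate}

\subsection{Geometric maximal functions}
Each small \textit{label} $\ell=(y,\omega)\in\R^{4m}$ determines a curve $\Gamma_\ell(t)=(\gamma_\ell(t),t)$ by the equation $\partial_y\phi(\Gamma_\ell(t);y)=\omega$. Let $T^\delta_\ell:=\{(x,t):|t|\leq\rho,\ |x-\gamma_\ell(t)|\leq\delta\}$. For $|y|,|\omega|\leq\rho$, the Kakeya and Nikodym maximal functions are
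\[
\cK^\delta g(y):=\sup_{|\omega|\leq\rho}\frac{1}{|T^\delta_{y,\omega}|}\int_{T^\delta_{y,\omega}}|g|,\qquad
\cN^\delta g(\omega):=\sup_{|y|\leq\rho}\frac{1}{|T^\delta_{y,\omega}|}\int_{T^\delta_{y,\omega}}|g| .
\]
We write $\bK_{p\to s}(\phi;\beta)$ if, for some $\rho>0$ and all $\varepsilon>0$, we have $\|\cK^\delta\|_{L^p\to L^s}\lesssim_\varepsilon\delta^{-\beta-\varepsilon}$. The statement $\bN_{p\to s}(\phi;\beta)$ is defined in the same way.

\subsection{Universal estimates}
Set
\begin{gather*}
q(n,\sigma):=2+\frac{4}{3m-d(\phi)}=2\cdot\frac{\sigma+2(n+1)}{\sigma+2(n-1)},\qquad q(n):=q(n,0)=2+\frac2m,\\
\alpha_{\mathrm H}(q):=\frac12-(m+1)\Big(\frac12-\frac1q\Big),\qquad \alpha_{\mathrm{LS}}(q):=\frac1q+m\Big(\frac12-\frac1q\Big).
\end{gather*}
The theorems of H\"ormander \cite{Hor} and Stein \cite{Stein} give
\begin{equation}\label{eq:stein}
\|S^\lambda f\|_q\lesssim\lambda^{\alpha_{\mathrm H}(q)}\|f\|_2\qquad\text{for }2\leq q\leq q(n),
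\end{equation}
and $\bLS_q(\phi;\alpha_{\mathrm{LS}}(q))$ follows in the same range. Hickman and Iliopoulou \cite{HI} proved $\bH_{q\to q}(\phi)$ for $q>q(n,\sigma)$; the definite case is due to Guth, Hickman and Iliopoulou \cite{GHI}. The bush argument gives $\bK_{p\to p}(\phi;m/p)$ and $\bN_{p\to p}(\phi;m/p)$ for $p\geq m+1$ (see \cite{Wis}). Each of these estimates is sharp for some phase \cite{Bou,GHI,HI,CGGHIW}.

\section{Main results and overview of the argument}

\subsection{Compression}
Our aim is to identify all real analytic phases for which the universal estimates are sharp.

\begin{definition}
A \textit{compression} for $\phi$ is a triple $(L,J,Z)$, where $L\subset\R^{4m}$ and $Z\subset\R^n$ are real analytic submanifolds of dimensions $2m$ and $m+1$, $J$ is an open interval, and
\[
\Gamma_\ell(t)\in Z\qquad\text{for all }(\ell,t)\in L\times J.
\]
It is a \textit{Kakeya compression} if $(y,\omega)\mapsto y$ is a local diffeomorphism on $L$, and a \textit{Nikodym compression} if $(y,\omega)\mapsto\omega$ is.
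\end{definition}

For $z$ on one of these arcs, let $L_z$ be the set of $\ell\in L$ whose curve passes through $z$, and let
\[
M_z:=\{\partial_z\phi(z;y):(y,\omega)\in L_z\}\subset\Sigma_z
\]
be the corresponding set of frequencies. Both are $m$-dimensional manifolds (see \S\ref{ss:geom}).

\begin{definition}
A compression is \textit{$d$-cylindrical} if each connected component of each $M_z$ is everywhere tangent to a fixed $d$-dimensional linear subspace. It is \textit{flat} if it is $m$-cylindrical. We say $\phi$ \textit{admits} compressions of a given kind if, for every $\rho>0$, there is one with $L\times J\subset B(0,\rho)$.
\end{definition}

Every compression is $0$-cylindrical. A compression is flat when each $M_z$ is locally an affine $m$-plane.

\subsection{Beyond the universal estimates}

\begin{theorem}\label{thm:osc}
Let $n\geq3$ be odd and let $\phi$ be a real analytic H\"ormander-type phase of signature $\sigma$.
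\begin{enumerate}[I)]
\item The following are equivalent:
\begin{enumerate}[a)]
\item $\bH_{q\to q}(\phi)$ holds for some $q<q(n,\sigma)$;
\item $\bH_{\infty\to q}(\phi)$ holds for some $q<q(n,\sigma)$;
\item $\phi$ does not admit $d(\phi)$-cylindrical Kakeya compressions.
\end{enumerate}
\item The following are equivalent:
\begin{enumerate}[a)]
\item for every $2<q<q(n)$, $\bLS_q(\phi;\alpha)$ holds for some $\alpha<\alpha_{\mathrm{LS}}(q)$;
\item for some $2<q<q(n)$, $\bLS_q(\phi;\alpha)$ holds for some $\alpha<\alpha_{\mathrm{LS}}(q)$;
\item $\phi$ does not admit flat Nikodym compressions.
\end{enumerate}
\end{enumerate}
\end{theorem}

For the maximal functions, the shape of $M_z$ plays no part.

\begin{theorem}\label{thm:geom}
Let $n\geq3$ be odd and let $\phi$ be a real analytic H\"ormander-type phase.
\begin{enumerate}[I)]
\item The following are equivalent:
\begin{enumerate}[a)]
\item for every $m+1<p<\infty$, $\bK_{p\to p}(\phi;\beta)$ holds for some $\beta<m/p$;
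\item for some $m+1<p<\infty$, $\bK_{p\to 1}(\phi;\beta)$ holds for some $\beta<m/p$;
\item $\phi$ does not admit Kakeya compressions.
\end{enumerate}
\item The same is true with $\bN$ in place of $\bK$ and Nikodym in place of Kakeya.
\end{enumerate}
\end{theorem}

\subsection{Context for the results}\hfill

\noindent i) \textit{Sufficient conditions.} The search for weak conditions giving some improvement began with Bourgain \cite{Bou}. Chen, Gan, Guo, Hickman, Iliopoulou and Wright \cite{CGGHIW} proved $\bH_{\infty\to q}(\phi)$ for some $q<q(n)$ when $\phi$ is translation-invariant and satisfies their Hypothesis I). They improved the local smoothing estimate under their Hypothesis II), which includes a constant rank condition. Ballesta-Yag\"ue, Hickman and Roy \cite{BHR} went beyond $q(n,\sigma)$ for every signature, again assuming translation invariance and Hypothesis I). Explicit gains are known under finite contact order or rank conditions \cite{DGGZ,GLX,DGG}. Theorem~\ref{thm:osc} gives a condition which is necessary as well as sufficient, for all analytic phases.

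\medskip\noindent ii) \textit{Kakeya sets of minimal dimension.} The closest result to Theorem~\ref{thm:geom} is due to Guo, Guth, Nadjimzadah, Shen and Zhang \cite{GGNSZ}. They show that a \textit{semi-algebraic} family of curves in $\R^3$ has a Kakeya set of dimension $2$ only if it has one contained in a surface, and that otherwise the dimension is at least $2+\kappa$. They also develop the connection with totally geodesic surfaces. Since $\bK_{p\to1}(\phi;\beta)$ gives the lower bound $n-p\beta$ for Hausdorff dimension, Theorem~\ref{thm:geom} yields such a dichotomy, at the threshold $\frac{n+1}{2}$, for all analytic phases in all odd dimensions.

\medskip\noindent iii) \textit{Kakeya estimates do not decide the problem.} In \cite{Bou,CGGHIW,BHR} the oscillatory gain is deduced from a gain for a maximal function. In \S\ref{ss:ex} we give a phase for which the first holds and the second fails.

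\medskip\noindent iv) \textit{What is not proved.} Our gains are not explicit. They cannot be uniform in $\phi$, and analyticity cannot be weakened to smoothness (see \S\ref{ss:nonunif}). We prove nothing about even dimensions, where the bush argument is not sharp.

\subsection{Overview of the proof}
We do not use polynomial partitioning. If the bush argument is almost sharp, then a large proportion of pairs of points in the union of the tubes are joined by a tube. By taking $m+1$ successive cones we find an analytic submanifold $Z$ which captures much of the union (\S\ref{ss:structure}). This step is in the spirit of Christ's method of refinements \cite{Christ}. The manifold $Z$ belongs to a fixed finite-dimensional family. A single {\L}ojasiewicz inequality therefore shows that an approximate compression forces an exact one (\S\ref{ss:tangent}).

For the oscillatory operators we combine refined decoupling with a two-ends argument \cite{Wolff}, as in Wang--Wu \cite{WW} and \cite{BHR}. The new point is that, if the manifolds $M_z$ are not cylinders, the last stage of the decoupling can be improved (\S\ref{sec:osc}). The converse implications are proved in \S\ref{sec:nec}.

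\section{Examples and applications}

For a label $\ell$, write $A(t):=\partial^2_{yy}\phi(\Gamma_\ell(t);y)$. Differentiating the equation of the curves shows that a compression with $L=\{(y,\omega(y))\}$, or with $L=\{(y(\omega),\omega)\}$, satisfies
\begin{equation}\label{eq:rank}
\operatorname{rank}\big(A(t)-\partial_y\omega\big)\leq m,\qquad\text{or}\qquad\operatorname{rank}\big(\mathrm{Id}-A(t)\,\partial_\omega y\big)\leq m,
\end{equation}
respectively. By analyticity this holds along the whole curve.

\subsection{The non-compression hypotheses}
Let $\phi$ be translation-invariant in the sense of \cite{CGGHIW}, so that $A(0)=0$. The first condition in \eqref{eq:rank} expresses every $(m+1)\times(m+1)$ minor of $A(t)$ as a linear combination of its smaller minors, for $y$ in an open set. So Hypothesis I) excludes all Kakeya compressions. For $n=3$, the second condition expresses $1$ as a linear combination of $\det A(t)$ and the entries of $A(t)$. So part a) of Hypothesis II) excludes all Nikodym compressions, and the constant rank condition is not needed.

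\subsection{A compression which is not flat}\label{ss:ex}
Let $n=3$ and
\[
\phi=x\cdot y+\tfrac12ty_1^2-t^2y_1y_2+\tfrac12(t^3-2t)y_2^2 ,
\]
which has signature $0$. The curves with $\omega=(-2y_2,0)$ lie in the surface $x_2=-tx_1$. Thus Hypothesis I) fails and the universal Kakeya estimate is sharp. For a $2\times2$ matrix $\Omega$,
\[
\det(A(t)-\Omega)=-\Omega_{11}t^3-(2+\Omega_{12}+\Omega_{21})t^2+(2\Omega_{11}-\Omega_{22})t+\det\Omega ,
\]
and this cannot vanish identically if $\Omega$ is symmetric. A flat compression has $\partial_y\omega$ symmetric, by Lemma~\ref{lem:geom} iv). Hence $\bH_{q\to q}(\phi)$ holds for some $q<4$.

\subsection{Riemannian distance functions}
Consider a Riemannian metric near $0\in\R^n$, in Fermi coordinates about a geodesic which forms the $t$-axis. For small $\varepsilon>0$, the function $\phi(z;y):=\operatorname{dist}(z,(y,\varepsilon))$ is a definite H\"ormander-type phase. Its curves with direction $y$ are the geodesics through $(y,\varepsilon)$; see \cite{DGGZ}.

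\begin{corollary}
For every real analytic metric in odd dimension $n\geq3$, this phase satisfies $\bH_{q\to q}(\phi)$ for some $q<2\cdot\frac{3n+1}{3n-3}$.
\end{corollary}

\begin{proof}
A Kakeya compression gives an analytic field of initial velocities $v(y)$, transverse to $\{t=\varepsilon\}$, such that $(y,s)\mapsto\exp_{(y,\varepsilon)}(sv(y))$ has rank at most $m+1$ on an open set. By analyticity the same holds at $s=0$, where the rank is $n$. So there is no such compression, and Theorem~\ref{thm:osc} applies.
\end{proof}

For $n=3$, compare the results and the conjecture on these operators in \cite[\S2]{DGG}.

\subsection{The gain is not uniform}\label{ss:nonunif}
For $N\geq3$, perturb Bourgain's example \cite{Bou} to
\[
\phi=x\cdot y+ty_1y_2+\tfrac12t^2y_2^2+\tfrac12t^Ny_1^2 .
\]
Here $\det(A(t)-\Omega)$ has degree $N+2$, so there is no Kakeya compression. Let $f$ be a cutoff of $e^{i\lambda y_1^2/2}$. Stationary phase in the variable $y_1+ty_2$ gives $|S^\lambda f(\lambda z)|\gtrsim\lambda^{-1/2}$ when $|x_1|\leq c$, $|x_2-tx_1|\leq c/\lambda$ and $|t|\leq c\lambda^{-1/N}$. So $\bH_{\infty\to q}(\phi)$ forces $q\geq4-2/N$. Replacing $t^N$ by $e^{-1/t^2}$ gives a smooth phase with no Kakeya compression and no gain.

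\section{Geometric preliminaries}

\subsection{The setting}
We treat two cases together. In \textit{Case I)} we put $\pi(y,\omega):=y$, and $\cP$ consists of $\phi$ and the rescaled phases
\begin{equation}\label{eq:resc}
\psi(z;y)=r^{-1}\big(\phi(z_*+rz;y)-\phi(z_*;y)\big),\qquad|z_*|\leq\rho_0,\quad0\leq r\leq1 .
\end{equation}
These depend analytically on $(z_*,r)$, including at $r=0$. In \textit{Case II)} we put $\pi(y,\omega):=\omega$ and $\cP:=\{\phi\}$. From now on, curves are those of some $\psi\in\cP$, and all constants are uniform in $\psi$. The letters $c,C$ denote constants depending only on $\phi$ and $\rho_0$.

Let $\cA:=[-\rho_0,\rho_0]^{4m}$ and $I:=[-\rho_0,\rho_0]$. By H1), H2) and the inverse function theorem, if $\rho_0$ is small then
\begin{equation}\label{eq:two}
\ell\mapsto\big(y,\gamma_\ell(t)\big)\qquad\text{and}\qquad\ell\mapsto\Big(\gamma_\ell(t),\frac{\gamma_\ell(t')-\gamma_\ell(t)}{t'-t}\Big)
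\end{equation}
are uniformly biholomorphic on a complex neighbourhood of $2\cA$, and holomorphic in $t,t'$ near $2I$. For $t=t'$ the quotient means $\dot\gamma_\ell(t)$. Thus a curve is determined by two points, or by a point and a velocity.

Let $\NC(d)$ be the statement that no $\psi\in\cP$ has a $d$-cylindrical compression with $L\times J\subset2\cA\times2I$ on which $\pi$ is a local diffeomorphism. If $\phi$ does not admit $d$-cylindrical Kakeya (in Case II), Nikodym) compressions, then $\NC(d)$ holds for small $\rho_0$. Indeed, for $r>0$ a compression for \eqref{eq:resc} rescales to one for $\phi$, with the same directions $y$ and the same sets $M_z$. For $r=0$ the curves are lines whose velocity determines $y$. An open piece of $Z$ is then an affine plane, so $y$ is confined to an $m$-dimensional set on an open part of $L$.

\subsection{The geometry of a compression}\label{ss:geom}
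Let $(L,J,Z)$ be a compression and $t\in J$. The map $\ell\mapsto\gamma_\ell(t)$ has rank at most $m$ on $L$. By \eqref{eq:two}, two such maps together form an immersion, so the rank is exactly $m$. Hence $L_z$ and $M_z$ are $m$-dimensional manifolds.

Fix $z=\Gamma_\ell(t)$ and let $\Xi v:=\partial_z\langle\partial_y\psi(z;y),v\rangle$. This identifies $\R^{2m}$ with the tangent space to $\Sigma_z$. The second fundamental form of $\Sigma_z$ with respect to the normal $\dot\Gamma_\ell(t)$ is $\dot A(t)$, where $A(t):=\partial^2_{yy}\psi(\Gamma_\ell(t);y)$. Let $\varpi$ be the standard symplectic form on the space of labels, and put
\[
K:=\{v:(v,A(t)v)\in T_\ell L\},\qquad K':=\{v:(v,A(t)v)\in(T_\ell L)^\varpi\}.
\]
By a second fundamental form of $M_z$ we mean its component in some normal direction.

\begin{lemma}\label{lem:geom}\hfill
\begin{enumerate}[i)]
\item $\Xi K=TM_z$ and $\Xi K'=(T_zZ)^\perp$. The radical of $\dot A|_K$ is $K\cap K'$, and it has dimension at most $d(\phi)$.
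\item If $d\geq d(\phi)$ and all second fundamental forms of all the $M_z$ have rank at most $m-d$, then the compression is $d$-cylindrical.
\item If the compression is $d(\phi)$-cylindrical, the fixed subspace is $N_z:=\Xi(K\cap K')$.
\item If the compression is flat, then $L$ is Lagrangian.
\end{enumerate}
\end{lemma}

\begin{proof}
i) If $(\dot y,\dot\omega)\in T_\ell L$ moves $\Gamma_\ell(t)$ with velocity $\dot z$, then
\[
\langle\Xi v,\dot z\rangle=\langle v,\dot\omega-A\dot y\rangle=\varpi\big((v,Av),(\dot y,\dot\omega)\big).
\]
This gives the two identities. If $v\in K$ at time $t$ and $v'\in K'$ at time $t'$, then $\langle(A(t')-A(t))v,v'\rangle=0$. Letting $t'\to t$ and counting dimensions, $K'$ is the $\dot A$-orthogonal complement of $K$. So the radical is $K\cap K'$. It is isotropic, which bounds its dimension.

ii) The form $\mathrm{II}_0:=\dot A|_K$ is a second fundamental form of $M_z$. By i), $d=d(\phi)$ and the radical $N:=TM_z\cap(T_zZ)^\perp$ has dimension $d$. Since $N$ is a maximal isotropic subspace, $\mathrm{II}_0$ is definite on a complement of $N$ in $TM_z$. Write $\mathrm{II}_0$ and any other second fundamental form as block matrices
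\[
\begin{pmatrix}P&0\\0&0\end{pmatrix},\qquad\begin{pmatrix}P_1&P_2\\P_2^\top&P_3\end{pmatrix},
\]
with $P$ definite. The rank hypothesis gives $\varepsilon P_3=\varepsilon^2P_2^\top(P+\varepsilon P_1)^{-1}P_2$ for small $\varepsilon$. Hence $P_3=0$ and then $P_2=0$. It follows that the derivative along $M_z$ of a section of $N$ is tangent to $M_z$. This derivative also lies in the fixed space $(T_zZ)^\perp$. So $N$ is locally constant.

iii) A fixed tangent subspace lies in the radical of every second fundamental form, and so in that of $\mathrm{II}_0$. Now use i).

iv) Here $\mathrm{II}_0=0$, so $K=K'$ at all times. By \eqref{eq:two}, the spaces $T_\ell L_z$ at two different times span $T_\ell L$. Thus $T_\ell L\subset(T_\ell L)^\varpi$.
\end{proof}

\subsection{The bush argument}
A measure $\nu$ on $\frac12\cA$ is \textit{$\delta$-admissible} if $\nu(\pi^{-1}B(u,s))\lesssim s^{2m}$ for all $u$ and all $s\geq\delta$, with a fixed implied constant. Its mass satisfies $\|\nu\|\lesssim1$. We write $\nu_B$ for its restriction to $B$, and define the \textit{multiplicity}
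\[
W_\delta\nu(x,t):=\delta^{-2m}\nu\{\ell:|x-\gamma_\ell(t)|\leq\delta\}\qquad\text{for }t\in I,
\]
with $W_\delta\nu:=0$ otherwise. Note that $\int W_\delta\nu\sim\|\nu\|$. The next lemma is a form of Bourgain's bush argument \cite{Bou2}.

\begin{lemma}\label{lem:bush}
Let $\nu$ be $\delta$-admissible and $K,A\geq1$.
\begin{enumerate}[i)]
\item There is a Borel function $\ell\mapsto t_\ell$ such that, for all $x$ and all $t\in I$,
\[
\delta^{-2m}\nu\{\ell:|x-\gamma_\ell(t)|\leq\delta,\ |t-t_\ell|\geq K^{-1}\}\lesssim K^m\|\nu\|^{1/2}\delta^{-m}.
\]
\item The integral of $W_\delta\nu$ over $\{W_\delta\nu\geq A\|\nu\|^{1/2}\delta^{-m}\}$ is $O(A^{-1/m}\|\nu\|)$.
\item If $B$ ranges over boundedly overlapping cubes of side $s\geq\delta$, then
\[
\sum_B\int_{\{W_\delta\nu_B\geq A(s/\delta)^m\}}W_\delta\nu_B\lesssim A^{-1/m}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h:=(K\delta)^m\|\nu\|^{1/2}$. As long as the remaining tubes through some point have mass greater than $h$, remove them, and let $t_\ell$ be the time coordinate of that point. At most $\|\nu\|/h$ bushes are removed. For the labels that remain, put $t_\ell:=0$. By \eqref{eq:two}, the tubes of one bush which contain $(x,t)$, with $|t-t_\ell|\geq K^{-1}$, have labels in a ball of radius $O(K\delta)$. So the measure in i) is $O(h+(K\delta)^{2m}\|\nu\|/h)=O(h)$.

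For ii), we may assume $A$ is large and take $K=cA^{1/m}$. On the given set, at least half of $W_\delta\nu$ comes from labels with $|t-t_\ell|<K^{-1}$. These contribute $O(\|\nu\|/K)$ to the integral. Part iii) follows because $\|\nu_B\|\lesssim s^{2m}$.
\end{proof}

\subsection{Asymptotic notation}
Our inverse arguments run along a sequence $\delta\to0$, on which $\psi$, $\nu$ and all other data may depend. We write $X\lessapprox Y$ if $X\leq\delta^{-o(1)}Y$, uniformly in any auxiliary cubes, points or labels. We write $X\approx Y$ if also $Y\lessapprox X$. A quantity is \textit{negligible} if it is $O_N(\delta^N)$ for all $N$. \textit{Definable} always refers to the structure $\R_{\mathrm{an}}$; the facts (A1)--(A3) that we need are listed in the appendix.

\section{Non-concentration}

\subsection{Finding analytic structure}\label{ss:structure}
Let $k\leq m+1$, let $z_0,\dots,z_k\in\R^n$ and let $\tau=(t_1,\dots,t_k)$. Put $w_0:=z_0$. Recursively, let $\ell_j$ be the label of the curve through $w_{j-1}$ and $z_j$, and put $w_j:=\Gamma_{\ell_j}(t_j)$. We call $(z_0,\dots,z_k;\tau)$ \textit{$\eta$-regular} if all the $\ell_j$ exist in $\cA$, all times lie in $I$, the times of $w_{j-1}$ and $z_j$ differ by at least $\eta$, and
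\[
|\partial_{t_1}w_k\wedge\dots\wedge\partial_{t_k}w_k|\geq\eta .
\]

Suppose this holds with $k=m+1$. By \eqref{eq:two}, $w_{m+1}$ is holomorphic and bounded on the complex ball of radius $c\eta^C$ about $\tau$. Permute the coordinates of $x=(x^1,x^2)\in\R^m\times\R^m$ suitably. By the inverse function theorem, the image of $w_{m+1}$ near $w_{m+1}(\tau)$ is then a graph
\[
Z=\{(x^1,h(x^1,t),t):(x^1,t)\in D\}.
\]
Here $D$ is a ball of radius $c'\eta^{C'}$, and $h$ extends to a bounded holomorphic function on the complex ball $3D$. Let $\cZ(\varepsilon)$ be the set of all pairs $(\psi,Z)$ arising in this way, for any $\eta$, for which $D$ has radius at least $\varepsilon$. These pairs form one definable family, which does not depend on $\delta$ or $\nu$.

\begin{proposition}\label{prop:structure}
Let $\nu$ be $\delta$-admissible and $\delta\leq\Delta\approx\delta$. Let $X$ be a union of $\lessapprox\delta^{-m-1}$ lattice $\delta$-cubes with $\int_XW_\Delta\nu\gtrapprox1$. Then there are $\eta\approx1$ and $(\psi,Z)\in\cZ(\eta)$ such that $Z$ meets $\gtrapprox\delta^{-m-1}$ cubes of $X$.
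\end{proposition}

\begin{proof}
Let $F:=\Delta^{-4m}\,\nu*\chi_{B(0,C\Delta)}$, so that $F\lesssim\delta^{-2m}$. For $t\in I$ put
\[
\cM F(z):=\int F\big(y,\partial_y\psi(z;y)\big)\,\ud y .
\]
Then $W_\Delta\nu\lesssim\cM F$, and $\cM(F\chi_B)\lesssim W_{C\Delta}\nu_{CB}$ for cubes $B$ of side at least $\Delta$. By H1),
\begin{equation}\label{eq:fubini}
\int_E\cM F\sim\int F(\ell)\,|\{t\in I:\Gamma_\ell(t)\in E\}|\,\ud\ell .
\end{equation}
We prove the following by induction on $k\leq m+1$.

\medskip\noindent\textbf{Claim.} If $E\subset X$ and $\int_E\cM F\gtrapprox1$, then there are $z_0,\dots,z_k$, a number $\eta\approx1$ and a set $\cT\subset I^k$ with $|\cT|\gtrapprox1$ such that $(z_0,\dots,z_k;\tau)$ is $\eta$-regular and $w_k(\tau)\in E$ for all $\tau\in\cT$.

\medskip The case $k=0$ is trivial, so let $k\geq1$.

\step{Step 1: Transverse curves.} By \eqref{eq:fubini} there is $\theta\approx1$ such that the set $\cA'$ of labels whose curves spend time at least $\theta$ in $E$ satisfies $\int_E\cM(F\chi_{\cA'})\geq\theta$. Partition the labels into cubes $B$ of side $s\approx1$. Let $\cM'(z)$ be the sum of those terms $\cM(F\chi_{\cA'\cap B})(z)$ which are at most $A(s/\delta)^m$. By Lemma~\ref{lem:bush} iii), we may fix $A\approx1$, independently of $s$, so that $\int_E\cM'\geq\theta/2$. Since $|X|\lessapprox\delta^m$, there is $\beta\approx1$, also independent of $s$, such that
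\[
E':=\{z\in E:\cM'(z)\geq\beta\delta^{-m}\}\qquad\text{satisfies}\qquad\int_{E'}\cM F\geq\theta/4 .
\]

Let $z\in E'$ and let $V\subset\R^n$ be a linear subspace of dimension at most $m$. The curves through $z$ whose tangent vector is within $s$ of $V$ have labels in $O(s^{1-m})$ cubes $B$. They contribute $O(As\delta^{-m})$ to $\cM'(z)$. Choose $s\approx1$ so that this is at most $\beta\delta^{-m}/2$. As $F\lesssim\delta^{-2m}$, there is then a set of directions $y$, of measure $\gtrapprox\delta^m$, for which the curve through $z$ has label in $\cA'$ and tangent vector at distance at least $s$ from $V$.

Let $E(z,V)$ be the set of points of $E$ which lie on these curves, at times differing from that of $z$ by at least $\theta/4$. By \eqref{eq:two},
\begin{equation}\label{eq:reach}
|E(z,V)|\gtrapprox\delta^m\gtrapprox|E| .
\end{equation}

\step{Step 2: Taking a cone.} Apply the induction hypothesis to $E'$, obtaining $z_0,\dots,z_{k-1}$ and $\cT'$. For $\tau'\in\cT'$, let $V(\tau')$ be the span of the vectors $\partial_{t_i}w_{k-1}(\tau')$. It has dimension $k-1\leq m$. By \eqref{eq:reach} and Fubini's theorem, some $z_k$ belongs to $E(w_{k-1}(\tau'),V(\tau'))$ for a set of $\tau'\in\cT'$ of measure $\gtrapprox1$. For each such $\tau'$ we have $\ell_k\in\cA'$. So there is a set of times $t_k$, of measure at least $\theta/2$, which differ from the time of $z_k$ by at least $\theta/4$ and satisfy $w_k\in E$. Let $\cT$ be the set of these pairs $(\tau',t_k)$.

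It remains to bound the Jacobian. For $i<k$ let $e_i(t):=\partial_{t_i}[\gamma_{\ell_k}(t)]$. At the time of $w_{k-1}$, the vector $(e_i,0)$ equals $\partial_{t_i}w_{k-1}$ modulo $\dot\Gamma_{\ell_k}$. By transversality, $|e_1\wedge\dots\wedge e_{k-1}|\gtrapprox1$ at that time. Each $e_i$ vanishes at the time of $z_k$. Hence, by \eqref{eq:two}, the $e_i(t_k)$ are the images of those vectors under a linear map whose inverse has norm $O(\theta^{-1})$. Finally, $\partial_{t_i}w_k=(e_i(t_k),0)$ for $i<k$, and $\partial_{t_k}w_k=\dot\Gamma_{\ell_k}(t_k)$. This proves the claim.

\step{Step 3: Concluding the argument.} Take $k=m+1$ and $E=X$. Cover $\cT$ by $\approx1$ many balls, centred in $\cT$, so small that $w_{m+1}$ maps each injectively into the graph attached to its centre. One ball meets $\cT$ in measure $\gtrapprox1$. For its graph $Z$, the set $Z\cap X$ has $(m+1)$-dimensional measure $\gtrapprox1$. A single cube accounts for $\lessapprox\delta^{m+1}$ of this.
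\end{proof}

\subsection{Curves tangent to a graph}\label{ss:tangent}
In this subsection we assume $\NC(d)$, where either $d=0$ or $d(\phi)\leq d\leq m$. For $(\psi,Z)\in\cZ(\eta)$, put
\[
g_\ell(t):=\gamma^2_\ell(t)-h(\gamma^1_\ell(t),t).
\]
Given $\zeta=(x^1,t,v)$ with $(x^1,t)\in2D$, $t\in I$ and $v\in\R^m$, let $\ell(\zeta)=(y(\zeta),\omega(\zeta))$ be the label with
\[
\gamma^1_\ell(t)=x^1,\qquad\dot\gamma^1_\ell(t)=v,\qquad g_\ell(t)=\dot g_\ell(t)=0 .
\]
Let $\Omega_Z$ be the bounded set of $\zeta$ for which this label exists in $\cA$. The map $\ell(\zeta)$ is analytic on the $c\eta^C$-neighbourhood of $\Omega_Z$, and its derivatives of order at most $3$ are $O(\eta^{-C})$. For $z=(x^1,h(x^1,t),t)$, the map
\[
\xi_z(v):=\partial_z\psi(z;y(\zeta))
\]
is an embedding with Lipschitz inverse. We define three continuous definable functions on $\Omega_Z$.
\begin{itemize}
\item $\fD(\zeta):=|\ddot g_{\ell(\zeta)}(t)|$.
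\item $\fJ(\zeta)$ is the least singular value of $\partial_{(x^1,v)}[\pi\circ\ell](\zeta)$.
\item $\fR(\zeta)$ is the maximum, over unit normals $e$ to $\xi_z$ at $v$, of the $(m-d+1)$-th largest singular value of $\partial^2_{vv}\langle\xi_z,e\rangle$. If $d=0$ we put $\fR:=0$.
\end{itemize}
They are locally Lipschitz with constant $O(\eta^{-C})$.

\begin{lemma}\label{lem:loj}
There is $N$ such that, for all small $\varepsilon$ and all $(\psi,Z)\in\cZ(\varepsilon)$, the set
\[
\{\zeta\in\Omega_Z:\fJ\geq\varepsilon,\ \fD+\fR\leq\varepsilon^N\}
\]
is covered by $O(\varepsilon^{-2m})$ balls of radius $\varepsilon$.
\end{lemma}

\begin{proof}
Let $\Theta(\varepsilon)$ be the infimum of $\sup_{\mathbf B}(\fD+\fR)$ over all $(\psi,Z)\in\cZ(\varepsilon)$ and all balls $\mathbf B\subset\Omega_Z$ of radius $\varepsilon$ on which $\fJ\geq\varepsilon$. If there are none, put $\Theta(\varepsilon):=1$. This function is definable.

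Suppose $\Theta(\varepsilon)=0$ for some $\varepsilon$. By compactness of $\cP$ and Montel's theorem, we obtain $\psi\in\cP$, an analytic graph $Z$ and a ball on which $\fD=\fR=0$ and $\fJ>0$. The curves are the solutions of a second order differential equation. The identity $\fD=0$ says that the associated vector field is tangent to the manifold of positions in $Z$ and velocities tangent to $Z$. So the curves $\ell(x^1,t_0,v)$, for $(x^1,t_0,v)$ near the centre of the ball and $t_0$ fixed, stay in $Z$ for times near $t_0$. They form a compression. As $\fJ>0$, the map $\pi$ is a local diffeomorphism on it. Its manifolds $M_z$ are parametrised by $\xi_z$, so it is $d$-cylindrical by Lemma~\ref{lem:geom} ii); for $d=0$ there is nothing to check. This contradicts $\NC(d)$.

Thus $\Theta>0$, and (A2) gives $\Theta(\varepsilon)>\varepsilon^N$ for small $\varepsilon$. The set in the lemma therefore contains no ball of radius $\varepsilon$, and so lies within $\varepsilon$ of its boundary. That boundary has dimension at most $2m$, and (A3) applies.
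\end{proof}

\begin{proposition}\label{prop:tangent}
Let $\nu$ be $\delta$-admissible and $(\psi,Z)\in\cZ(\eta)$. Suppose $\eta\approx\varepsilon\approx1$, $\varepsilon\leq c\eta^C$ and $\delta_0\approx\delta$. Write $\zeta(\ell,t):=(\gamma^1_\ell(t),t,\dot\gamma^1_\ell(t))$ and
\begin{align*}
\cI&:=\{(\ell,t)\in\tfrac12\cA\times I:(\gamma^1_\ell(t),t)\in2D,\ |g_\ell(t)|\leq\delta_0\},\\
\cG&:=\{(\ell,t)\in\cI:|\dot g_\ell(t)|\leq\delta_0/\varepsilon,\ \fR(\zeta(\ell,t))\geq\varepsilon^N/2\}.
\end{align*}
Then $(\nu\times\ud t)(\cI\setminus\cG)\lesssim\eta^{-C}\varepsilon$.
\end{proposition}

\begin{proof}
Fix $\ell$. By (A1), the set of $t$ with $|g_\ell|\leq\delta_0$ and $|\dot g_\ell|>\delta_0/\varepsilon$ is a union of $O(1)$ intervals. Each has length $O(\varepsilon)$, as one sees by considering one large component of $\dot g_\ell$ at a time. The same is true of the set where $|\dot g_\ell|\leq\delta_0/\varepsilon$ and $|\ddot g_\ell|>\delta_0/\varepsilon^2$. Discard these times. For the remaining $(\ell,t)\in\cI$, and with $\zeta=\zeta(\ell,t)$, we have
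\begin{equation}\label{eq:close}
|\ell-\ell(\zeta)|\lesssim\delta_0/\varepsilon\lessapprox\delta,
\end{equation}
and hence $\fD(\zeta)\lessapprox\delta$. So, if $(\ell,t)\notin\cG$ and $\delta$ is small, either $\fJ(\zeta)<\varepsilon$ or $\zeta$ lies in the set of Lemma~\ref{lem:loj}.

For the first alternative, fix $t$ and cover the possible $(x^1,v)$ by $O(\varepsilon^{-2m})$ balls of radius $\varepsilon$. If a ball contains a point with $\fJ<\varepsilon$, Taylor's theorem shows that its image under $\pi\circ\ell$ lies in a box of dimensions $O(\eta^{-C})(\varepsilon\times\dots\times\varepsilon\times\varepsilon^2)$. By \eqref{eq:close} and admissibility, the corresponding labels have mass $O(\eta^{-C}\varepsilon^{2m+1})$.

For the second alternative, each of the $O(\varepsilon^{-2m})$ balls of Lemma~\ref{lem:loj} confines $\ell$ to a ball of radius $O(\eta^{-C}\varepsilon)$ and $t$ to an interval of length $2\varepsilon$. This again gives measure $O(\eta^{-C}\varepsilon^{2m+1})$ for each ball. Summing over the balls completes the proof.
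\end{proof}

\section{Geometric maximal estimates}

\begin{proposition}\label{prop:mult}
Assume $\NC(0)$. There is $\eta>0$ such that every $\delta$-admissible $\nu$ satisfies
\[
\int_{\{W_\delta\nu\geq\delta^{-m+\eta}\}}W_\delta\nu\lesssim\delta^\eta .
\]
\end{proposition}

\begin{proof}
Otherwise, along some sequence $\delta\to0$, there are sets $E$ on which $W_\delta\nu\gtrapprox\delta^{-m}$ and for which $\int_EW_\delta\nu\gtrapprox1$. Let $X$ be the union of the lattice $\delta$-cubes which meet $E$. On each of them $W_{C\delta}\nu\gtrapprox\delta^{-m}$ on a fixed proportion of the cube or of a neighbour, so there are $\lessapprox\delta^{-m-1}$ of them. Proposition~\ref{prop:structure} gives a graph $Z$ which meets $\gtrapprox\delta^{-m-1}$ of these cubes. Hence $(\nu\times\ud t)(\cI)\gtrapprox1$ for a suitable $\delta_0\approx\delta$. But $\cG$ is empty when $d=0$. Choosing $\varepsilon\approx1$ small enough in Proposition~\ref{prop:tangent} gives a contradiction.
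\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:geom})]
Clearly a) implies b). If $\phi$ admits a compression of the relevant kind, let $g$ be the indicator of the $\delta$-neighbourhood of a compact piece of $Z$. Then $\|g\|_p\sim\delta^{m/p}$, while the maximal function is $\gtrsim1$ on a fixed open set. So b) implies c).

Assume c), and let $m+1<p<\infty$, so that $\theta:=m(p'-1)\in(0,1)$. We claim that, for some $\eta'>0$ and all $\delta$-admissible $\nu$,
\begin{equation}\label{eq:Wp}
\int(W_\delta\nu)^{p'}\lesssim\delta^{-\theta+\eta'}\|\nu\| .
\end{equation}
Summing Lemma~\ref{lem:bush} ii) over dyadic $A$ bounds the integral by $\|\nu\|^{(p'-1)/2}\delta^{-\theta}\|\nu\|$. This suffices if $\|\nu\|\leq\delta^{\eta/2}$. Suppose instead that $\|\nu\|>\delta^{\eta/2}$. The region $W_\delta\nu\leq\delta^{-m+\eta}$ gives an acceptable contribution. For dyadic $A\geq\delta^\eta$, the integral of $W_\delta\nu$ over $\{W_\delta\nu\sim A\delta^{-m}\}$ is $O(\min\{\delta^{\eta/2},A^{-1/m}\}\|\nu\|)$, by Proposition~\ref{prop:mult} and Lemma~\ref{lem:bush}. Multiplying by $(A\delta^{-m})^{p'-1}$ and summing gives \eqref{eq:Wp}.

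Now take $\rho\leq\rho_0/2$ and linearise $\cK^\delta g$ by a measurable choice of $\omega(y)$. For a set $E$ of directions, let $\nu$ be the image of Lebesgue measure on $E$ under $y\mapsto(y,\omega(y))$. This measure is admissible, so
\[
\int_E\cK^\delta g\lesssim\int|g|\,W_\delta\nu\lesssim\delta^{-m/p+\eta'/p'}|E|^{1/p'}\|g\|_p .
\]
This is a weak type $(p,p)$ bound with a gain, for every $p$ in an open interval. Interpolation gives a). The Nikodym case is identical, with $y$ and $\omega$ exchanged.
\end{proof}

\section{Oscillatory estimates}\label{sec:osc}

\subsection{Wave packet decomposition}
Let $\rho$ be small compared with $\rho_0$, let $R\geq1$ and put $\delta:=R^{-1/2}$. Let $\psi\in\cP$, and let $\mathfrak a$ range over a bounded subset of $C^\infty_c(\D_{4\rho})$. Fix a real $\chi\in C_c^\infty((-1,1)^{2m})$ with $\sum_{k\in\Z^{2m}}\chi(\cdot-k)^2=1$. For $\ell=(y_\ell,\omega_\ell)\in\delta\Z^{4m}$ put
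\[
\varphi_\ell(y):=e^{-iR\omega_\ell\cdot y}\chi\big((y-y_\ell)/\delta\big).
\]
Fourier series give $f=\sum_\ell b_\ell\varphi_\ell$ with $b_\ell=(2\pi\delta)^{-2m}\langle f,\varphi_\ell\rangle$. For a set $\T$ of labels, define
\[
u_\T(z):=\delta^{-2m}\int e^{iR\psi(z;y)}\mathfrak a(z;y)\sum_{\ell\in\T}b_\ell\varphi_\ell(y)\,\ud y,
\]
and let $\nu_\T$ be the measure with mass $\delta^{2m}|b_\ell|^2$ at each $\ell\in\T$. By non-stationary phase, labels outside $\frac12\cA$ contribute negligibly, and we omit them. We write $u$ and $\nu$ for the full sums, and always assume that $\nu$ is $\delta$-admissible. Non-stationary phase and \eqref{eq:stein} give
\begin{equation}\label{eq:wp}
|u_{\{\ell\}}(z)|\lesssim_N|b_\ell|\big(1+\delta^{-1}|x-\gamma_\ell(t)|\big)^{-N},\qquad\|u_\T\|_2^2\lesssim\|\nu_\T\| .
\end{equation}

\subsection{Decoupling}
We use the following theorem of Bourgain and Demeter \cite{BD}. Consider a compact smooth hypersurface in $\R^{k+1}$ with non-zero Gaussian curvature, and let $d$ be the smaller of its numbers of positive and negative principal curvatures. Let the $G_j$ have Fourier supports in the $K^{-2}$-neighbourhoods of boundedly overlapping $K^{-1}$-caps. Then
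\begin{align}
\big\|\textstyle\sum G_j\big\|_p&\lesssim_\varepsilon K^{d(\frac12-\frac1p)+\varepsilon}\big(\textstyle\sum\|G_j\|_p^2\big)^{1/2}&&\text{for }2\leq p\leq2+\tfrac4{k-d},\label{eq:l2}\\
\big\|\textstyle\sum G_j\big\|_p&\lesssim_\varepsilon K^{k(\frac12-\frac1p)+\varepsilon}\big(\textstyle\sum\|G_j\|_p^p\big)^{1/p}&&\text{for }2\leq p\leq2+\tfrac4k.\label{eq:lp}
\end{align}
The constants are uniform under uniform bounds on smoothness and curvature. For the rest of this section we fix
\[
p:=2+\frac{4}{2m-d(\phi)}>q(n,\sigma).
\]
The next lemma is a refined decoupling inequality in the sense of \cite{GIOW}; compare \cite{BHR}. We include a proof because we need it for all cap sizes.

\begin{lemma}\label{lem:refined}
Let $\varepsilon>0$, $\Delta:=\delta^{1-\varepsilon}$ and $H\geq1$. If $\T$ lies in a cube of side $s\in[\delta,1]$, then
\[
\int_{\{W_\Delta\nu_\T\leq H\}}|u_\T|^p\lesssim_\varepsilon\delta^{-C\varepsilon}\big((s/\delta)^{d(\phi)}H\big)^{p/2-1}\|\nu_\T\| .
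\]
\end{lemma}

\begin{proof}
Let $V_\T:=\sum_{\ell\in\T}|b_\ell|^2(1+\delta^{-1}|x-\gamma_\ell(t)|)^{-N_0}$. If $N_0=N_0(\varepsilon)$ is large, then $V_\T\lesssim\delta^{-2m\varepsilon}W_\Delta\nu_\T+1$. So it suffices to show
\begin{equation}\label{eq:weighted}
\int|u_\T|^pV_\T^{1-p/2}\lesssim_\varepsilon\delta^{-C\varepsilon}(s/\delta)^{d(\phi)(p/2-1)}\|\nu_\T\| .
\end{equation}
Put $K:=\delta^{-\varepsilon}$. If $s\leq K^2\delta$, then $\T$ has $K^{O(1)}$ elements and \eqref{eq:weighted} follows from \eqref{eq:wp}. Otherwise, divide the cube into cubes $B$ of side $s/K$, and let $y_0$ be the direction of its centre. In the coordinates $(\omega,t)$, with $\omega=\partial_y\psi(z;y_0)$, we have
\[
\psi(z;y)-\psi(z;y_0)=\omega\cdot(y-y_0)+k(\omega,t;y).
\]
For $|y-y_0|\lesssim s$, all $(\omega,t)$-derivatives of $k$ are $O(s^2)$, and those of $\partial_yk$ are $O(s)$.

Tile by boxes $\Box$ of side $K^2\delta^2/s$ in $\omega$ and $K^2\delta^2/s^2$ in $t$. On $2\Box$, each $\partial_y\psi(z;y_\ell)$ varies by $O(\delta)$. So each $V_{\T\cap B}$ is constant there, up to a bounded factor. Moreover, $Rk$ differs from its linearisation in $(\omega,t)$ by a bounded function which is smooth at the scale of $\Box$.

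Multiply $u_{\T\cap B}$ by $e^{-iR\psi(z;y_0)}$ and by a bump function adapted to $\Box$, and rescale $\Box$ to a cube of side $K^2$. Up to a negligible error, the result has Fourier support within $\delta^{-\varepsilon^2}K^{-2}$ of an $O(K^{-1})$-cap. The cap lies on the parabolic rescaling of an $s$-cap of $\Sigma_z$, where $z$ is the centre of $\Box$. For each cap, only $O(1)$ cubes $B$ are not negligible. We apply \eqref{eq:l2}, and then H\"older's inequality in the form
\[
\Big(\sum_Bx_B^2\Big)^{p/2}\leq\Big(\sum_BV_{\T\cap B}\Big)^{p/2-1}\sum_Bx_B^p\,V_{\T\cap B}^{1-p/2}.
\]
Summing over the boxes,
\[
\int|u_\T|^pV_\T^{1-p/2}\lesssim_\varepsilon\delta^{-C\varepsilon^2}K^{d(\phi)(p/2-1)}\sum_B\int|u_{\T\cap B}|^pV_{\T\cap B}^{1-p/2}+\delta^{10n}\|\nu_\T\| .
\]
At most $1/\varepsilon$ iterations give \eqref{eq:weighted}.
\end{proof}

The next lemma supplies the gain. Its proof is an iteration of the type used by Pramanik and Seeger \cite{PS}.

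\begin{lemma}\label{lem:gain}
Let $\max\{1,d(\phi)\}\leq d\leq m$ and $s:=\delta^{1/2}$. Let $(\psi,Z)\in\cZ(\eta)$ with $\eta\approx1$, let $z\in Z$, and let $M^*$ be the set of points $\xi_z(v)$ at which $\fR\geq\kappa$, where $\kappa\approx1$. Suppose the $G_j$ have Fourier supports at distance $\lessapprox\delta$ from $M^*$, contained in boundedly overlapping balls of radius $O(s)$. Then
\[
\big\|\textstyle\sum G_j\big\|_p^p\lessapprox s^{-(m+d-1)(p/2-1)}\sum\|G_j\|_p^p .
\]
\end{lemma}

\begin{proof}
Put $k:=m-d+1$ and note that $p\leq2+4/k$. Fix $\varepsilon>0$. At a cost of $\delta^{-C\varepsilon}$, divide the $G_j$ into groups whose frequencies have diameter $\delta^\varepsilon$.

Consider a group whose frequencies lie within $\lessapprox r$ of a point of $M^*$, where $s<r\leq\delta^\varepsilon$. Put $r':=\max\{r^{3/2},s\}$. There are a normal $e$ at that point and orthonormal coordinates $(\alpha,\beta)\in\R^k\times\R^{d-1}$ on the tangent plane such that, on the Fourier supports,
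\[
|\langle\xi,e\rangle-Q_1(\alpha)-Q_2(\beta)|\lessapprox r^3+\delta\lesssim(r')^2 .
\]
Here the origin is placed at the chosen point, the quadratic form $Q_1$ has eigenvalues of modulus $\approx1$, and $Q_2$ has norm $\lessapprox1$.

Sort the $G_j$ according to $r'$-cubes in $\beta$. Interpolating between $L^2$ and $L^\infty$, this costs $\lessapprox(r/r')^{(d-1)(p-2)}$ in the $p$-th power of the norm. On each such cube $Q_2$ is affine, up to an error $\lessapprox(r')^2$. So we may apply \eqref{eq:lp} to the graph of $Q_1$, after a parabolic rescaling and with the other physical variables frozen. This sorts the $G_j$ according to $r'$-cubes in $\alpha$, at a cost $\lessapprox(r/r')^{k(p/2-1)}$.

The total cost of passing from $r$ to $r'$ is $\lessapprox(r/r')^{(m+d-1)(p/2-1)}$. After $O_\varepsilon(1)$ steps we reach $r=s$, and each group has $\lessapprox1$ members. As $\varepsilon$ is arbitrary, the lemma follows.
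\end{proof}

\subsection{Non-concentration of mass}

\begin{proposition}\label{prop:key}
Assume $\NC(d)$, where $d(\phi)\leq d\leq m$. There is $\eta>0$ such that, whenever $\nu$ is $\delta$-admissible,
\[
\int_{\{|u|^2\geq\delta^{-m-d+\eta}\}}|u|^2\lesssim\delta^\eta .
\]
\end{proposition}

\begin{proof}
Otherwise, along some sequence $\delta\to0$, there are sets $E$ with
\begin{equation}\label{eq:E}
|u|^2\gtrapprox\delta^{-m-d}\ \text{ on }E,\qquad\int_E|u|^2\gtrapprox1 .
\end{equation}
Let $\Delta:=\delta^{1-\varepsilon}$, where $\varepsilon\to0$ so slowly that the tails in \eqref{eq:wp} are negligible outside the $\Delta$-tubes and Lemma~\ref{lem:refined} holds with a loss $\lessapprox1$. For a lattice $\delta$-cube $Q$, put
\[
W_\T(Q):=\Delta^{-2m}\nu\{\ell\in\T:T^\Delta_\ell\cap2Q\neq\emptyset\},
\]
where tubes now extend over all $t\in I$. We omit the subscript when $\T$ is the full set of labels. On $2Q$ we have $W_\Delta\nu_\T\leq W_\T(Q)\lesssim W_{C\Delta}\nu_\T$.

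Let $\chi_Q$ be a bump function equal to $1$ on $Q$ and supported in $2Q$, and let $z_Q\in Q$. We linearise $\psi$ in $z$, as in the proof of Lemma~\ref{lem:refined}. Up to negligible errors,
\begin{equation}\label{eq:freq}
\chi_Qu_{\{\ell\}}\text{ has Fourier support in }R\cdot B\big(\partial_z\psi(z_Q;y_\ell),\Delta\big).
\end{equation}
In particular, again up to negligible errors, Plancherel's theorem gives
\begin{equation}\label{eq:orth}
\int_Q|u_\T|^2\lessapprox|Q|\,W_\T(Q).
\end{equation}

\step{Step 1: Finding the graph.} By \eqref{eq:orth} and Lemma~\ref{lem:bush}, the cubes with $W(Q)\geq A\delta^{-m}$ contribute $\lessapprox A^{-1/m}$ to $\int_E|u|^2$. By \eqref{eq:E} and Lemma~\ref{lem:refined} with $s=1$, the cubes with $W(Q)\leq A^{-1}\delta^{-m}$ contribute $\lessapprox A^{1-p/2}$. Choose $A\approx1$ large enough to discard both classes.

There remain $\lessapprox\delta^{-m-1}$ cubes, since $\sum_Q|Q|W(Q)\lesssim1$. By \eqref{eq:orth}, each contributes $\lessapprox\delta^{m+1}$. So there are $\approx\delta^{-m-1}$ cubes with $W(Q)\approx\delta^{-m}$ and $\int_{E\cap Q}|u|^2\approx\delta^{m+1}$. Apply Proposition~\ref{prop:structure} to their union. We obtain $\eta_0\approx1$, a pair $(\psi,Z)\in\cZ(\eta_0)$, and a union $X$ of cubes meeting $Z$ such that
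\[
\theta:=\int_{E\cap X}|u|^2\approx1 .
\]
For each $Q\subset X$ we choose $z_Q\in Z\cap Q$.

\step{Step 2: Discarding wave packets.} Apply Proposition~\ref{prop:tangent} with $\delta_0:=C\eta_0^{-C}\Delta$ and a parameter $\varepsilon_0\approx1$, which we take to be a multiple of $\delta$. Partition time into intervals $J$ of length $\varepsilon_0$, aligned with the cubes. Let
\[
\T_J:=\{\ell:\{\ell\}\times J\subset\cG\}.
\]
By (A1), each slice $\{t:(\ell,t)\in\cG\}$ has $O(1)$ components. Hence the pairs $(\ell,t)\in\cI$ with $t\in J$ and $\ell\notin\T_J$, taken over all $J$, have measure $O(\eta_0^{-C}\varepsilon_0)$. If $Q\subset X$ and $T^\Delta_\ell$ meets $2Q$, then $(\ell,t)\in\cI$ for all times $t$ of $Q$. Writing $J(Q)$ for the interval which contains these times, we obtain
\begin{equation}\label{eq:disc1}
\sum_{Q\subset X}|Q|\,W_{\T_{J(Q)}^c}(Q)\lessapprox\varepsilon_0 .
\end{equation}

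Next, partition the labels into cubes $B$ of side $s:=\delta^{1/2}$. Call $B$ \textit{light} at $Q$ if $W_B(Q)\leq A_0(s/\delta)^m$. By Lemma~\ref{lem:bush} iii),
\begin{equation}\label{eq:disc2}
\sum_Q\ \sum_{B\text{ not light at }Q}|Q|\,W_B(Q)\lessapprox A_0^{-1/m}.
\end{equation}
On each $Q\subset X$, define
\[
u':=\sum_{B\text{ light at }Q}u_{B\cap\T_{J(Q)}}.
\]
The losses in \eqref{eq:disc1} and \eqref{eq:disc2} do not depend on $\varepsilon_0$ or $A_0$. By \eqref{eq:orth}, we may therefore choose $\varepsilon_0\approx A_0\approx1$ so that $\int_X|u-u'|^2\leq\theta/10$. Then $|u'|\geq|u|/2$ on a subset of $E\cap X$ on which the integral of $|u|^2$ is at least $\theta/2$. By \eqref{eq:E},
\begin{equation}\label{eq:lower}
\int_X|u'|^p\gtrapprox\delta^{-(m+d)(p/2-1)}.
\end{equation}
If $d=0$, then $\cG=\emptyset$ and $u'=0$, which is already a contradiction. So let $d\geq1$.

\step{Step 3: Decoupling.} Let $Q\subset X$, let $z_Q=(x_Q^1,x_Q^2,t)$, and let $\ell\in\T_{J(Q)}$ be such that $T^\Delta_\ell$ meets $2Q$. Then $(\ell,t)\in\cG$. The point $\zeta':=(x^1_Q,t,\dot\gamma^1_\ell(t))$ is at distance $\lessapprox\delta$ from $\zeta(\ell,t)$. Hence $\fR(\zeta')\gtrapprox1$, and $|y_\ell-y(\zeta')|\lessapprox\delta$ by \eqref{eq:close}.

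Thus $\partial_z\psi(z_Q;y_\ell)$ is at distance $\lessapprox\delta$ from the set $M^*$ of Lemma~\ref{lem:gain}. Among the cubes $B$ with a given range of directions, only $O(1)$ have a tube meeting $2Q$. So, by \eqref{eq:freq}, that lemma applies after dilating by $R$. Up to negligible errors,
\[
\int_Q|u'|^p\lessapprox s^{-(m+d-1)(p/2-1)}\sum_{B\text{ light at }Q}\int_{2Q}|u_{B\cap\T_{J(Q)}}|^p .
\]
Sum over $Q$. For each $B$, and each of the $\approx1$ intervals $J$, apply Lemma~\ref{lem:refined} with $H=A_0(s/\delta)^m$. This gives
\[
\int_X|u'|^p\lessapprox\big(s^{-(m+d-1)}(s/\delta)^{m+d}\big)^{p/2-1}=\delta^{(p/2-1)/2}\,\delta^{-(m+d)(p/2-1)},
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\subsection{H\"ormander-type operators}
We shall use the $\varepsilon$-removal lemma of \cite[\S12]{GHI}, which is valid for every signature. Suppose that $\bar q\geq2$ and that
\[
\|S^\lambda f\|_{L^q(B_R)}\lesssim_{\varepsilon,a}R^\varepsilon\|f\|_q
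\]
for all $q\geq\bar q$, all $\varepsilon>0$, all amplitudes, and all balls of radius $1\leq R\leq\lambda$. Then $\bH_{q\to q}(\phi)$ holds for $q>\bar q$.

\begin{proof}[Proof (of Theorem~\ref{thm:osc} I), c) $\Rightarrow$ a))]
We work in Case I), with $d:=d(\phi)$. Put $\Lambda:=\delta^{-m-d}$, and let $\eta<1$ be as in Proposition~\ref{prop:key}. For $f$ supported in the unit ball, let
\[
\|f\|_{*,R}^2:=\sup_{y_0}\,\delta^{-2m}\int_{B(y_0,\delta)}|f|^2 .
\]
Note that $\|f\|_{*,R'}\lesssim\|f\|_{*,R}\lesssim\|f\|_\infty$ for $R'\leq R$. Fix $q<q(n,\sigma)$, close to $q(n,\sigma)$. Let $\mathfrak C(R)$ be the least constant such that
\begin{equation}\label{eq:ind}
\int_{B_{\rho R}}|S^\lambda f|^q\leq\mathfrak C(R)\,\|f\|_2^2\,\|f\|_{*,R}^{q-2}
\end{equation}
for all $\lambda\geq R$ and all balls of radius $\rho R$. Trivially, $\mathfrak C(R)\lesssim R^n$.

\step{Step 1: Two ends.} Normalise $\|f\|_{*,R}=1$. We may assume that the ball has centre $\lambda z_*$ with $|z_*|\leq\rho_0$. Take $\psi$ as in \eqref{eq:resc} with $r=R/\lambda$, and decompose $e^{i\lambda\phi(z_*;\cdot)}f$ into wave packets. Then $\nu$ is admissible and $\|\nu\|\lesssim\|f\|_2^2$. Up to a negligible error,
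\[
S^\lambda f(\lambda z_*+Rz)=\delta^{2m}u(z)\qquad\text{for }|z|\leq\rho .
\]
Let $\varepsilon>0$ be small, $K:=R^\varepsilon$ and $\Delta:=\delta^{1-\varepsilon}$. Let $t_\ell$ be given by Lemma~\ref{lem:bush} i), for $\Delta$-tubes. Cover $\{|z|\leq\rho\}$ by boundedly overlapping balls $\mathbf b$ of radius $\rho/K$, and let $t_{\mathbf b}$ be the time of the centre of $\mathbf b$.

Call $\ell$ \textit{far} from $\mathbf b$ if $|t_\ell-t_{\mathbf b}|>2/K$. Call $\ell$ \textit{related} to $\mathbf b$ if it is not far and its $\Delta$-tube meets $\mathbf b$. All other wave packets are negligible on $\mathbf b$.

Each label is related to $O(1)$ balls. So the sums $f_{\mathbf b}$ of the related wave packets satisfy $\sum_{\mathbf b}\|f_{\mathbf b}\|_2^2\lesssim\|f\|_2^2$ and $\|f_{\mathbf b}\|_{*,R/K}\lesssim1$. Their total contribution to \eqref{eq:ind} is $O(\mathfrak C(R/K)\|f\|_2^2)$.

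\step{Step 2: The far wave packets.} Let $\T$ be the set of labels far from $\mathbf b$. On $\mathbf b$ we have $W_\Delta\nu_\T\lesssim K^m\|\nu\|^{1/2}\delta^{-m}$. By Lemma~\ref{lem:refined},
\begin{equation}\label{eq:farp}
\int_{\mathbf b}|u_\T|^p\lesssim_\varepsilon\delta^{-C\varepsilon}\big(\max\{\|\nu\|^{1/2},\delta^m\}\Lambda\big)^{p/2-1}\|\nu\| .
\end{equation}
We claim that there is $\eta'>0$, independent of $\varepsilon$ and of $q$ near $q(n,\sigma)$, such that
\begin{equation}\label{eq:farq}
\int_{\mathbf b}|u_\T|^q\lesssim_\varepsilon\delta^{\eta'-C\varepsilon}\Lambda^{q/2-1}\|\nu\| .
\end{equation}
If $\|\nu\|\leq\delta^{\eta/2}$, this follows by H\"older's inequality from \eqref{eq:farp} and the $L^2$ bound in \eqref{eq:wp}. Suppose $\|\nu\|>\delta^{\eta/2}$. The region where $|u_\T|^2\leq\delta^\eta\Lambda$ contributes $O((\delta^\eta\Lambda)^{q/2-1}\|\nu\|)$. On its complement, Proposition~\ref{prop:key} bounds the integral of $|u_\T|^2$ by $O(\delta^{\eta/2}\|\nu\|)$. As $q(n,\sigma)<p$, H\"older's inequality and \eqref{eq:farp} again give \eqref{eq:farq}.

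\step{Step 3: Concluding the argument.} Multiply \eqref{eq:farq} by $R^n\delta^{2mq}$ and sum over the $O(K^n)$ balls. The far wave packets contribute to \eqref{eq:ind} at most a multiple of
\[
\delta^{(3m-d)(q/2-1)-2+\eta'-C\varepsilon}\|f\|_2^2 .
\]
Since $(3m-d)(q/2-1)=2$ at $q=q(n,\sigma)$, we may fix $q<q(n,\sigma)$ and $\varepsilon>0$ so that the exponent is positive. Then
\[
\mathfrak C(R)\lesssim\mathfrak C(R^{1-\varepsilon})+1 .
\]
Iterating $O(\log\log R)$ times gives $\mathfrak C(R)\lesssim(\log(2+R))^{O(1)}$. In particular, $S^\lambda$ is of restricted type $(q,q)$ on $R$-balls, with a logarithmic constant. Interpolating with the trivial $L^\infty$ bound and applying the $\varepsilon$-removal lemma gives $\bH_{\tilde q\to\tilde q}(\phi)$ for every $\tilde q>q$.
\end{proof}

\subsection{Variable Schr\"odinger propagators}

\begin{proof}[Proof (of Theorem~\ref{thm:osc} II), c) $\Rightarrow$ a))]
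We work in Case II), with $d:=m$ and $R:=\lambda$. Let $\|f\|_\infty\leq1$, and decompose $\delta^{2m}\hat f$ into wave packets. Up to a negligible error, $U^\lambda f(\lambda z)=u(z)$. The coefficients are
\[
b_\ell=(2\pi)^{-2m}\int f(R\omega_\ell+x/\delta)\,\hat\chi(x)\,e^{-ix\cdot y_\ell/\delta}\,\ud x .
\]
For fixed $\omega_\ell$, these are the Fourier coefficients of a bounded periodic function. So $\sum_{y_\ell}|b_\ell|^2\lesssim1$, and $\nu$ is admissible.

By \eqref{eq:stein}, $\int|u|^{q(n)}\lesssim\delta^{-2}=\delta^{-2m(q(n)/2-1)}$. Let $2<q<q(n)$. Splitting at $|u|^2=\delta^{-2m+\eta}$ and using Proposition~\ref{prop:key} and H\"older's inequality, we obtain
\[
\int|u|^q\lesssim\delta^{-2m(q/2-1)+\eta'}
\]
for some $\eta'>0$. After rescaling, this reads
\[
\|U^\lambda f\|_q\lesssim\lambda^{\alpha_{\mathrm H}(q)+m-\eta''}\|f\|_\infty,\qquad\eta'':=\eta'/(2q).
\]
By \eqref{eq:stein} we also have $\|U^\lambda f\|_q\lesssim\lambda^{\alpha_{\mathrm H}(q)}\|f\|_2$. Interpolation gives an $L^q\to L^q$ bound with exponent $\alpha_{\mathrm{LS}}(q)-(1-2/q)\eta''$.
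\end{proof}

\section{Sharpness of the universal estimates}\label{sec:nec}

In both parts of Theorem~\ref{thm:osc}, a) clearly implies b). It remains to show that b) implies c). The constructions below extend the examples of \cite{Bou,GHI,HI,CGGHIW} to arbitrary compressions.

\begin{proof}[Proof (of Theorem~\ref{thm:osc} I), b) $\Rightarrow$ c))]
Let $d:=d(\phi)$. Given $\rho>0$, take a $d$-cylindrical Kakeya compression so near the origin that its points $(z;y)$ lie in $\D_\rho$. Shrinking $L$, we may assume that $L=\{(y,\omega(y))\}$ and that the exterior derivative $\varpi_L$ of $\omega(y)\cdot\ud y$ has constant rank $2r$. By Darboux's theorem, locally
\[
\omega(y)\cdot\ud y=\ud g+\mathsf p\cdot\ud\mathsf q,
\]
where $(\mathsf p,\mathsf q)$ is a submersion to $\R^{2r}$ whose fibres are tangent to $\ker\varpi_L$.

Let $a$ be supported near a point $(z_0;y_0)$ of the compression and equal to $1$ close to it. Let $\chi_0$ be a bump function with much smaller support about $y_0$, and let $\chi_1$ be a bump function supported in $B(0,1/2)\subset\R^{2r}$. With $\delta:=\lambda^{-1/2}$, define
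\[
f:=\chi_0\sum_{(\mathsf p_0,\mathsf q_0)\in\delta\Z^{2r}}e^{-i\lambda(g+\mathsf p_0\cdot\mathsf q)}\,\chi_1\Big(\frac{\mathsf p-\mathsf p_0}{\delta},\frac{\mathsf q-\mathsf q_0}{\delta}\Big).
\]
The terms have disjoint supports, so $\|f\|_\infty\sim\|f\|_2\sim1$.

\step{Step 1: The total mass.} Let $S_tf(x):=S^\lambda f(\lambda x,\lambda t)$. By H1), $\lambda^{2m}S_t^*S_t$ is a semiclassical pseudodifferential operator with parameter $\lambda^{-1}$ (see \cite{Zw}). Its principal symbol at $(y,\omega)$ is a positive multiple of $|a|^2|\det\partial^2_{xy}\phi|^{-1}$, evaluated at $(\Gamma_{y,\omega}(t);y)$. We have $\|(i\lambda^{-1}\partial_y-\omega(y))f\|_2\lesssim\delta$. Hence $\lambda^{2m}\|S_tf\|_2^2\gtrsim1$ for $t$ in a fixed interval, and so
\begin{equation}\label{eq:mass}
\|S^\lambda f\|_2^2\gtrsim\lambda .
\end{equation}

\step{Step 2: Concentration near $Z$.} Fix $\varepsilon>0$. Each term of $S^\lambda f(\lambda z)$ is an oscillatory integral with phase $\lambda\Phi$, where $\Phi:=\phi(z;y)-g-\mathsf p_0\cdot\mathsf q$. On its support,
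\[
\partial_y\Phi=\partial_y\phi(z;y)-\omega(y)+O(\delta).
\]
By non-stationary phase, the integral is negligible unless $z=z'+b$, where $z'\in Z$, $b\perp T_{z'}Z$ and $|b|\leq\delta^{1-\varepsilon}$.

Let $Y$ be the set of directions in $L_{z'}$. By Lemma~\ref{lem:geom} i), $|\partial_y\phi(z';y)-\omega(y)|\sim\operatorname{dist}(y,Y)$. So we may also insert a cutoff $\chi_2(\beta(y)/\delta^{1-\varepsilon})$, where $\beta$ is a system of $m$ defining functions for $Y$ and $\chi_2=1$ on a large ball.

\step{Step 3: Concentration in the directions $N_{z'}$.} Let $e\in N_{z'}$ be a unit vector. Along $Y$, the vector field $X:=\Xi^{-1}e$ lies in $K\cap K'$, by Lemma~\ref{lem:geom} iii). It is therefore tangent to $Y$ and lies in $\ker\varpi_L$. Extend it to a section of $\ker\varpi_L$ near $Y$. Then $X\mathsf p=X\mathsf q=0$, and $X$ preserves the ideal generated by $\beta$. So all $X$-derivatives of the amplitude are bounded. Moreover,
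\[
X\Phi=\langle\partial_y\phi(z'+b;y)-\omega(y),X\rangle .
\]
For $b=0$, this vanishes to second order on $Y$, because $X\in K'$. Its $b$-gradient at $b=0$ equals $e$ on $Y$. Hence $X\Phi-\langle b,e\rangle$ lies in the square of the ideal generated by $b$ and $\beta$. This difference and all its $X$-derivatives are therefore $O(\delta^{2-2\varepsilon})$. If $|\langle b,e\rangle|\geq\delta^{2-3\varepsilon}$, repeated integration by parts along $X$ shows that the integral is negligible.

\step{Step 4: Concluding the argument.} We have shown that $S^\lambda f$ is negligible outside a set of measure $O(\lambda^n\delta^{m+d-C\varepsilon})$. By \eqref{eq:mass} and H\"older's inequality, for $q\geq2$,
\[
\|S^\lambda f\|_q\gtrsim_\varepsilon\lambda^{\frac1q-\frac{3m-d}{2}(\frac12-\frac1q)-C\varepsilon}.
\]
If $q<q(n,\sigma)$ and $\varepsilon$ is small, the exponent is positive. So $\bH_{\infty\to q}(\phi)$ fails for $2\leq q<q(n,\sigma)$. As $S^\lambda f$ is bounded, it fails for smaller $q$ as well.
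\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:osc} II), b) $\Rightarrow$ c))]
Take a flat Nikodym compression near the origin. By Lemma~\ref{lem:geom} iv), locally $L=\{(\nabla g(\omega),\omega)\}$. Let $f(x):=e^{i\lambda g(x/\lambda)}\chi_0(x/\lambda)$. Here $\chi_0$ and $a$ are non-negative bump functions, with small supports about corresponding points of the compression. Then
\[
U^\lambda f(\lambda z)=\lambda^{2m}\iint e^{i\lambda(\phi(z;y)-\omega\cdot y+g(\omega))}a(z;y)\chi_0(\omega)\,\ud y\,\ud\omega .
\]
For $z\in Z$, the critical set of the phase is $L_z$, and the kernel of the Hessian is $TL_z$. As the supports are small, only one connected piece of $L_z$ is involved. The phase and the signature of its Hessian are constant on this piece. Stationary phase in the $3m$ transverse variables gives
\[
|U^\lambda f(\lambda z)|\gtrsim\lambda^{2m-3m/2}=\lambda^{m/2}
\]
on a fixed open piece of $Z$. Moving $z$ by at most $c/\lambda$ multiplies the amplitude by a uniformly smooth factor of size $1+O(c)$, so the bound persists. Therefore $\|U^\lambda f\|_q\gtrsim\lambda^{m/2+(m+1)/q}$, while $\|f\|_q\sim\lambda^{2m/q}$. The ratio is $\gtrsim\lambda^{\alpha_{\mathrm{LS}}(q)}$.
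\end{proof}

\appendix
\section{Tools from real analytic geometry}

A set is \textit{definable} in $\R_{\mathrm{an}}$ if it is described by a first order formula built from polynomials and from analytic functions restricted to compact boxes. A function is definable if its graph is. A \textit{definable family} is the family of fibres of one definable set. Infima and suprema over definable families are definable, and the boundary of a definable subset of $\R^k$ has dimension at most $k-1$. We use three further facts. For the first two see \cite{DM}, and for the third see \cite[Chapter 5]{YC}.
\begin{enumerate}[({A}1)]
\item The members of a definable family have a uniformly bounded number of connected components.
\item If $\Theta\colon(0,1)\to(0,\infty)$ is definable, then there is $N$ such that $\Theta(\varepsilon)>\varepsilon^N$ for all small $\varepsilon$. This is a form of the {\L}ojasiewicz inequality.
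\item Consider a definable family of subsets of a fixed bounded set, each of dimension at most $j$. For $0<\varepsilon<1$, each member is covered by $O(\varepsilon^{-j})$ balls of radius $\varepsilon$, with a uniform constant.
\end{enumerate}

\end{document}
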